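\documentclass[a4paper,reqno,10pt,oneside]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\e}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[Radial graphs with integrable mean curvature]{Radial graphs of prescribed integrable mean curvature\\ in the Lorentz-Minkowski space}
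\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem for radial graphs of prescribed mean curvature in $\LL^{n+1}$, $n\geq2$, in the weak sense, for every bounded domain of $\HH^n$, every spacelike boundary datum and every locally integrable curvature. The curvature may even be a measure: any measure if $n=2$, and any measure vanishing on $\Hs^{n-1}$-null sets if $n\geq3$, where the exponent $n-1$ is optimal. The proofs also apply to the Born-Infeld equation. They show that the energy minimizer is a weak solution for every $L^1$ charge, and that for $n\geq3$ there is no solution with two large point charges of opposite sign.
\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces of prescribed mean curvature which project injectively along the rays from a point are a classical subject in euclidean geometry, see for instance Serrin \cite{Serrin} for the Dirichlet problem and Treibergs and Wei \cite{TW} for closed hypersurfaces. In the Lorentz-Minkowski space $\LL^{n+1}$, that is $\R^{n+1}$ with the form $\langle x,y\rangle=x_1y_1+\dots+x_ny_n-x_{n+1}y_{n+1}$, the role of the sphere is played by the hyperbolic space $\HH^n=\{q;\ \langle q,q\rangle=-1,\ q_{n+1}>0\}$.

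Let $\Omega$ be a domain of $\HH^n$, $n\geq2$, and let $H$ be a function on the cone $\mathcal C_\Omega:=\{\lambda q;\ q\in\Omega,\ \lambda>0\}$. To a function $u$ with $|\nabla u|\leq 1$ we associate the radial graph $\Sigma(u):=\{e^{u(q)}q;\ q\in\Omega\}$ and the quantity $\nu=\nu(u):=(1-|\nabla u|^2)^{-1/2}$. We consider the two problems
\begin{equation}\label{P}\tag{$P_\pm$}
\begin{cases}
\displaystyle \pm\dv\Big(\frac{\nabla u}{\sqrt{1-|\nabla u|^2}}\Big)+\frac{n}{\sqrt{1-|\nabla u|^2}}=ne^uH(e^uq)&\text{in }\Omega,\\[6pt]
u=\varphi&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Bonheure and Iacopetti \cite[Theorem 1.3]{BI} solved $(P_-)$ for $\varphi=0$ on bounded $C^{3,\alpha}$ domains with a uniform exterior ball condition. They assume that $H$ is positive and $C^{1,\alpha}$, that $\lambda H(\lambda q)$ is non-increasing in $\lambda$, and that $r_1H(r_1q)>1>r_2H(r_2q)$ for some $r_1\leq1\leq r_2$. They obtain a unique solution with $r_1\leq e^u\leq r_2$, and they ask whether positivity and monotonicity are needed. Cora, Iacopetti and Maniscalco \cite{CIM} pointed out a sign inaccuracy in the derivation of the equation in \cite{BI}: the problem which says that $\Sigma(u)$ has mean curvature $H$ is $(P_+)$. They solved the latter on the whole of $\HH^n$ under analogous assumptions. We treat both signs.

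For cartesian graphs the equation is $-\dv(\nu\nabla u)=\rho$, which also describes the potential of a charge $\rho$ in Born-Infeld electrostatics. Bartnik and Simon \cite{BS} solved the Dirichlet problem for bounded curvature, and Gerhardt \cite{Ger} and Bartnik \cite{Bar} treated regular curvature in more general spacetimes. For rough $\rho$ the associated energy still has a minimizer, but since the Lagrangian is singular at $|\nabla u|=1$, it is not clear that the minimizer solves the equation. In $\R^n$ this question was studied in \cite{BDP,Haa,BI2,BIMM,DM}. In bounded domains, Byeon, Ikoma, Malchiodi and Mari \cite{BIMM} gave a positive answer when $n=2$ and $\rho$ is a finite measure which is in $L^2_\loc$ outside a compact $\Hs^1$-null set; see \cite{MM} for surfaces in three-dimensional spacetimes. For $n\geq 3$ they found a counterexample, in which $\rho$ is the sum of a function and two Dirac masses. To our knowledge, the best result for the Dirichlet problem in all dimensions is due to De Filippis and Mingione \cite[Theorem 1.5]{DM}. It requires $\rho\in L^1\cap L^2_\loc$ and, if $n\geq3$, that $\rho$ lies locally in a Lorentz space $L(n-1,s)$ with $s<\infty$.

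We prove that local integrability is enough, in every dimension.

\begin{definition}
A function is \emph{weakly spacelike} in $\Omega$ if it is locally Lipschitz and its gradient has norm at most $1$ a.e. A weakly spacelike $\varphi\in C(\overline\Omega)$ is a \emph{spacelike boundary datum} if $|\varphi(x)-\varphi(y)|<d(x,y)$ whenever $x\neq y$ belong to $\partial\Omega$ and the open geodesic segment $(x,y)$ lies in $\Omega$.
\end{definition}

This is the condition of \cite{BS}. It holds for $\varphi=0$, and it is necessary for the existence of a $C^1$ extension with $|\nabla u|<1$.

\begin{definition}
A \emph{weak solution} is a weakly spacelike $u\in C(\overline\Omega)$ such that $u=\varphi$ on $\partial\Omega$, $\nu(u)\in L^1_\loc(\Omega)$, and the equation holds in the sense of distributions.
\end{definition}

\begin{theorem}\label{main}
Let $\Omega$ be a bounded domain of $\HH^n$ and let $\varphi$ be a spacelike boundary datum. Let $H:\mathcal C_\Omega\to\R$ be a Borel function, continuous along each ray, such that
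\[
q\mapsto\sup_{1/R\leq\lambda\leq R}|H(\lambda q)|\quad\text{belongs to $L^1_\loc(\Omega)$ for every $R>1$.}
\]
Then, for either sign, \eqref{P} has a weak solution. Moreover:
\begin{itemize}
\item[a)] If $\lambda\mapsto\pm\lambda H(\lambda q)$ is non-decreasing on an interval $J$ for every $q$, there is at most one weak solution such that $e^u$ takes values in $J$.
\item[b)] If $0<r_1\leq r_2$, $r_1\leq e^\varphi\leq r_2$ on $\partial\Omega$, and $\pm(r_1H(r_1q)-1)\leq0\leq\pm(r_2H(r_2q)-1)$ in $\Omega$, there is a weak solution with $r_1\leq e^u\leq r_2$. Here $H(\lambda q)$ need only be defined for $\lambda\in[r_1,r_2]$, and $\Omega$ may be unbounded.
\item[c)] If $H$ is locally bounded, the solutions above can be taken in $W^{2,p}_\loc(\Omega)$ for all $p<\infty$, with $|\nabla u|<1$ in $\Omega$. If $H\in C^{k,\alpha}_\loc$, with $k\geq0$ and $\alpha\in(0,1)$, they belong to $C^{k+2,\alpha}_\loc(\Omega)$.
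\end{itemize}
\end{theorem}

Thus none of the assumptions of \cite{BI} is needed for existence, and $H$ may grow arbitrarily fast at the boundary. Parts a)--c) contain the statements of the existence and uniqueness theorems of \cite{BI}. For $\Omega=\HH^n$, part b) gives entire solutions without the positivity, the monotonicity and the $C^1$ bound assumed in \cite{CIM}. We do not address regularity up to the boundary or global bounds on $\nu$, which those papers obtain under their hypotheses. For bounded $H$ and $\Omega$, existence is within reach of the methods of \cite{BS,Bar}, and we deduce c) from \cite{BS}. The main novelty is the passage to $L^1$, where solutions may contain light segments (see \cite[Theorem 1.7]{BIMM}) and no bound on $\nu$ is possible.

Theorem \ref{main} comes from a result on measures. From now on $M$ is either $\HH^n$ or $\R^n$, $\kappa$ is a real number, $\Omega$ is a domain of $M$, and we study
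\begin{equation}\label{E}
\Q(u):=-\dv(\nu\nabla u)+\kappa\nu=f(q,u)\,\mu\quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\partial\Omega.
\end{equation}
We always assume that $\mu$ is a non-negative Radon measure on $\Omega$, and that $f:\Omega\times\R\to\R$ is Borel, continuous in the second variable, and satisfies $\sup_{|t|\leq T}|f(\cdot,t)|\in L^1_\loc(\Omega,\mu)$ for all $T$. Problem \eqref{P} is the case where $\mu$ is the volume measure, $\kappa=\mp n$ and $f(q,t)=\mp ne^tH(e^tq)$. The Born-Infeld equation is the case $M=\R^n$, $\kappa=0$. A \emph{light segment} of $u$ is a geodesic segment $[x,y]\subset\Omega$ with $|u(x)-u(y)|=d(x,y)>0$. We denote by $L(u)$ the union of all light segments.

\begin{theorem}\label{meas}
Let $\Omega\subset M$ be a bounded domain and let $\varphi$ be a spacelike boundary datum. There exist $u$ and a Borel function $m:\Omega\to[0,1]$ such that $u$ is a weak solution of
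\[
\Q(u)=m\,f(q,u)\,\mu\quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\partial\Omega,
\]
$m=1$ outside $L(u)$, and $\Hs^{n-1}(L(u))=0$. In particular, \eqref{E} has a weak solution if $n=2$, or if $\mu$ vanishes on $\Hs^{n-1}$-null sets. If $f$ is non-increasing in the second variable, \eqref{E} has at most one weak solution.
\end{theorem}

One can take as $u$ any local minimizer of the energy with boundary values $\varphi$. The restriction on $\mu$ for $n\geq3$ is optimal in terms of Hausdorff dimension.

\begin{theorem}\label{sharp}
Let $n\geq3$, $\kappa\in\R$, and let $\Omega\subset M$ be any bounded domain. The problem $\Q(u)=\rho$ in $\Omega$, $u=0$ on $\partial\Omega$, has no weak solution in the following cases:
\begin{itemize}
\item[a)] $\rho$ is a suitable finite signed measure which vanishes on all sets of Hausdorff dimension less than $n-1$;
\item[b)] $\rho=a\delta_{q_+}-b\delta_{q_-}$, for suitable $q_+\neq q_-$ in $\Omega$ and all sufficiently large $a,b>0$.
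\end{itemize}
\end{theorem}

Our last result concerns the Born-Infeld equation in the whole space. For $n\geq3$ and a finite signed measure $\rho$, the energy $\int_{\R^n}(1-\sqrt{1-|\nabla u|^2})-\int_{\R^n} u\,d\rho$ has a unique minimizer $u_\rho$ among the weakly spacelike functions of $D^{1,2}(\R^n)$, and these functions vanish at infinity (see \cite{BDP}).

\begin{theorem}\label{entire}
Let $n\geq3$.
\begin{itemize}
\item[a)] If at least one of $\rho^+,\rho^-$ vanishes on $\Hs^{n-1}$-null sets, then $u_\rho$ is a weak solution of $-\dv(\nu\nabla u)=\rho$ in $\R^n$. This covers every $\rho\in L^1(\R^n)$ and every finite positive measure.
\item[b)] There is $c_n>0$ such that, if $x\neq y$ and $a,b>c_n|x-y|^{n-1}$, the equation $-\dv(\nu\nabla u)=a\delta_x-b\delta_y$ has no weak solution in $\R^n$ vanishing at infinity.
\end{itemize}
\end{theorem}

Point charges do admit a solution when they are small or far apart, see \cite{BDP,BCF}. Existence in $\R^3$ for arbitrary point charges is asserted by Kiessling in \cite{Kie}; a gap in the original argument was noticed in \cite{BDP}, and a correction was later published. Part b) contradicts that assertion. Its proof is short and uses only Lemma \ref{atom} and Lemma \ref{model}.

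Let us describe the main idea. The variation $u+\e\eta$ of a minimizer need not be weakly spacelike, so we replace it by a $1$-Lipschitz envelope. The envelope has slope one on the set $S$ where it differs from $u+\e\eta$, so that all the area over $S$ is lost. However, $S$ is ruled by light segments of the envelope, and the Laplacian comparison for distance functions shows that the mean of $1-|\nabla u|$ on $S$ is $O(\e)$. This gives
\[
\int_S\sqrt{1-|\nabla u|^2}\leq C\e\int_S\nu=o(\e)
\]
as soon as $\nu$ is integrable. The loss is therefore invisible in the first variation, and no estimate on the second derivatives of $u$ is needed.

Several ingredients are borrowed. Restoring a constraint by an envelope in order to compute a first variation is familiar in optimal transport \cite{Gan}, and so is the Lipschitz dependence of rays used in Sect.~4 \cite{CFM,FM}. Laplacian comparison through support functions goes back to Calabi \cite{Cal}. The integrability of $\nu$ is obtained as in \cite{BDP,BIMM}. The model function of Sect.~8 is a variant of the one in \cite{BIMM}, where one also finds the idea of adding opposite charges along a light segment.

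The paper is organized as follows. Sect.~2 contains the preliminaries. In Sect.~3 we construct local minimizers and prove that $\nu$ is locally integrable, and in Sect.~4 we estimate the size of $L(u)$. In Sect.~5, the core of the paper, we derive the Euler-Lagrange equation. Sect.~6 contains two comparison lemmas. Theorems \ref{main} and \ref{meas} are proved in Sect.~7, and Theorems \ref{sharp} and \ref{entire} in Sect.~8.

\section{Notation and preliminary results}

We denote by $d$ the distance of $M$, by a dot its metric, and by $|E|$ the volume of $E$. Integrals are taken with respect to the volume unless otherwise indicated. Balls of $M$ are convex, so a function which is weakly spacelike in a ball is $1$-Lipschitz there. If $\nu\in L^1_\loc(\Omega)$ and $\rho$ is a signed Radon measure, then by mollification $\Q(u)=\rho$ is equivalent to
\[
\int_\Omega(\nu\nabla u\cdot\nabla\zeta+\kappa\nu\zeta)=\int_\Omega\zeta\,d\rho\qquad\text{for all }\zeta\in\Lip_c(\Omega).
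\]

For $V$ open and $\varphi\in C(\overline V)$ weakly spacelike in $V$, we set
\[
X(V,\varphi):=\{\psi\in C(\overline V);\ \psi\text{ is weakly spacelike in }V,\ \psi=\varphi\text{ on }\partial V\}.
\]
Let $\psi\in X(V,\varphi)$. Splitting a segment at its first and last points outside $V$, one sees that $\psi-\varphi$, extended by zero, is $2$-Lipschitz on $M$. In the same way, if $\varphi$ is weakly spacelike in a larger open set, so is the extension of $\psi$ by $\varphi$. Hence, for bounded $V$, the class $X(V,\varphi)$ is compact in $C(\overline V)$ and is closed under arbitrary suprema and infima. We denote its smallest and largest elements by $\underline\varphi_V$ and $\overline\varphi_V$.

A weakly spacelike function $u$ has slope one along each of its light segments, which therefore has a lower and an upper end. The set $L(u)$ is $\sigma$-compact. We often use the following \emph{corner property}: if $x$ is the upper end of a light segment and the lower end of another one, their union is a light segment. Indeed, otherwise the Lipschitz bound would fail across the corner at $x$. In particular, all light segments containing an interior point of a given one lie on the same geodesic.

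A \emph{light line} of $u$ in $\Omega$ is a connected component of the intersection of $\Omega$ with a complete geodesic, along which $u$ has slope one. If $u$ is bounded, a light line has finite length and both ends on $\partial\Omega$. Therefore
\begin{equation}\label{noline}
\text{if $\varphi$ is a spacelike boundary datum, a bounded $u\in X(\Omega,\varphi)$ has no light lines.}
\end{equation}

\begin{definition}
Let $S$ be a bounded open set. A function $h\in C(\overline S)$ is \emph{ruled} in $S$ if it is weakly spacelike in $S$ and each point of $S$ is the upper end of a light segment of $h$.
\end{definition}

In this case $|\nabla h|=1$ a.e.\ in $S$. By the corner property a light segment can be prolonged downwards until it reaches $\partial S$, so that
\begin{equation}\label{foot}
\text{for each $x\in S$ there is $y\in\partial S$ with $(y,x]\subset S$ and $h(x)=h(y)+d(x,y)$.}
\end{equation}

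\begin{lemma}\label{envelope}
Let $V$ be a bounded open set, let $w\in C(\overline V)$ satisfy $w\geq\underline\varphi_V$, and let $h$ be the largest element of $X(V,\varphi)$ such that $h\leq w$. Then $h$ is ruled in $V\cap\{h<w\}$. Moreover, $\overline\varphi_V$ and $-\underline\varphi_V$ are ruled in $V$.
\end{lemma}

\begin{proof}
Let $B=B_r(x)\Subset V\cap\{h<w\}$ and set $\tilde h(z):=\min_{y\in\partial B}(h(y)+d(y,z))$. Then $\tilde h\in X(B,h)$ and $h\leq\tilde h\leq h+2r$ in $B$. For small $r$ we have $\tilde h\leq w$ in $B$, so $\tilde h=h$ by maximality. Evaluating at $x$ we find the required segment. The last assertion follows by taking as $w$ a large constant, for the data $\varphi$ and $-\varphi$.
\end{proof}

The next result is used only for part c) of Theorem \ref{main}.

\begin{theorem}[{Bartnik and Simon \cite[Theorem 3.2 and Sect.~4]{BS}}]\label{BS}
Let $B\subset\R^n$ be a ball, let $\rho\in L^\infty(B)$, and let $v$ maximize $\psi\mapsto\int_B(\sqrt{1-|\nabla\psi|^2}+\rho\psi)$ in $X(B,v)$. Then every light segment of $v$ is contained in a light line. If $|v(x)-v(y)|<|x-y|$ for all distinct $x,y\in\partial B$, then $v\in C^1(B)\cap W^{2,2}_\loc(B)$, $|\nabla v|<1$ in $B$, and $-\dv(\nu(v)\nabla v)=\rho$.
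\end{theorem}

\section{Local minimizers}

For a Borel set $E\Subset\Omega$ we define
\[
I(u;E):=-\int_Ee^{-\kappa u}\sqrt{1-|\nabla u|^2}-\int_EF(q,u)\,d\mu,\qquad F(q,t):=\int_0^te^{-\kappa s}f(q,s)\,ds.
\]
If weakly spacelike functions $u_j$ converge locally uniformly to $u$, their gradients converge weakly. By convexity and dominated convergence, $I(u;E)\leq\liminf I(u_j;E)$.

\begin{definition}
A weakly spacelike function $u$ is a \emph{local minimizer} in $\Omega$ if $I(u;V)\leq I(\psi;V)$ for all open $V\Subset\Omega$ and all $\psi\in X(V,u)$.
\end{definition}

\begin{proposition}\label{exist}
Let $\varphi\in C(\overline\Omega)$ be weakly spacelike.
\begin{itemize}
\item[i)] If $\Omega$ is bounded, $X(\Omega,\varphi)$ contains a local minimizer.
\item[ii)] Let $\Omega$ be arbitrary, let $\mu$ be the volume measure and let $t_1\leq t_2$. Assume that $t_1\leq\varphi\leq t_2$ on $\partial\Omega$, that $f\geq\kappa$ for $t\leq t_1$, and that $f\leq\kappa$ for $t\geq t_2$. Then $X(\Omega,\varphi)$ contains a local minimizer with values in $[t_1,t_2]$.
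\end{itemize}
\end{proposition}

\begin{proof}
In case ii) we first truncate $\varphi$ so that it takes values in $[t_1,t_2]$. Let $\Omega_j\Subset\Omega$ be an exhaustion by open sets. By compactness and semicontinuity, $I(\cdot;\Omega_j)$ has a minimizer $u_j$ in $X(\Omega_j,\varphi)$, which we extend by $\varphi$. In case ii) the function $t\mapsto-e^{-\kappa t}-F(q,t)$, whose derivative is $e^{-\kappa t}(\kappa-f)$, is non-increasing for $t\leq t_1$ and non-decreasing for $t\geq t_2$. So truncation does not increase $I$, and we may assume $t_1\leq u_j\leq t_2$. In both cases a subsequence converges locally uniformly in $\overline\Omega$ to some $u\in X(\Omega,\varphi)$.

Let $V\Subset\Omega$ and $\psi\in X(V,u)$. Choose $\tau>0$ such that $V\cap\{|u-\psi|=\tau\}$ is null for both the volume and $\mu$; this excludes only countably many values. Set $E_j^\pm:=V\cap\{\pm(u_j-\psi)>\tau\}$, and define $E^\pm$ in the same way with $u$. For large $j$, the function $\max\{\psi-\tau,\min\{u_j,\psi+\tau\}\}$ belongs to $X(V,u_j)$, and hence
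\[
I(u_j;E_j^+\cup E_j^-)\leq I(\psi+\tau;E_j^+)+I(\psi-\tau;E_j^-).
\]
The characteristic functions of $E_j^\pm$ converge a.e.\ to those of $E^\pm$ for both measures, so the same inequality holds for $u$ and $E^\pm$. Letting $\tau\to0$ we get $I(u;V\cap\{u\neq\psi\})\leq I(\psi;V\cap\{u\neq\psi\})$. On $\{u=\psi\}$ the integrands agree a.e., and the proof is complete.
\end{proof}

\begin{proposition}\label{integrable}
If $u$ is a local minimizer without light lines in $\Omega$, then $\nu(u)\in L^1_\loc(\Omega)$.
\end{proposition}

\begin{proof}
Let $x\in V\Subset\Omega$, and suppose that $\underline u_V(x)=\overline u_V(x)$. Both numbers then equal $u(x)$. By Lemma \ref{envelope}, \eqref{foot} and the corner property, $x$ is interior to a light segment of $u$ with both ends on $\partial V$. If this happened for all $V$ in an exhaustion of $\Omega$, these segments would form a light line. So we can fix $V$ and $c$ with $\underline u_V(x)<c<\overline u_V(x)$.

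The function $\psi:=\max\{\underline u_V,\min\{c,\overline u_V\}\}\in X(V,u)$ is constant in a ball $B$ around $x$. For $\tau\in(0,1)$ set
\[
u_\tau:=u+\tau(\psi-u),\qquad D_\tau:=\tau^{-1}\big(\sqrt{1-|\nabla u_\tau|^2}-\sqrt{1-|\nabla u|^2}\big).
\]
From $I(u;V)\leq I(u_\tau;V)$ we get $\int_Ve^{-\kappa u}D_\tau\leq C$, with $C$ independent of $\tau$. By concavity $D_\tau\geq-1$ in $V$. In $B$ we have $\nabla u_\tau=(1-\tau)\nabla u$, so $D_\tau\to\nu|\nabla u|^2\in[0,+\infty]$ as $\tau\to0$. By Fatou's lemma $\nu|\nabla u|^2\in L^1(B)$, and we conclude since $\nu=\nu|\nabla u|^2+\nu^{-1}$.
\end{proof}

\section{An estimate for the set of light segments}

Under the hypothesis of the next proposition, \cite[Theorem 1.11]{DM} gives $\Hs^{n-1/2}(L(u))=0$ in $\R^n$, and $L(u)=\emptyset$ in $\R^2$. We need the exponent $n-1$, which is optimal by Lemma \ref{model}.

\begin{proposition}\label{small}
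Let $u$ be weakly spacelike in $\Omega$, with $\nu\in L^1_\loc(\Omega)$. Then $\Hs^{n-1}(L(u))=0$. In particular, $L(u)=\emptyset$ if $n=2$.
\end{proposition}

\begin{proof}
Fix a ball $B\Subset\Omega$ and numbers $\ell,R>0$, $c\in\R$. Let $\mathcal G$ be the family of unit speed geodesics $\gamma:\R\to M$ such that $B_{3\ell}(\gamma(0))\subset B$ and $u(\gamma(t))=c+t$ for $|t|\leq2\ell$. Let $G$ be the union of the sets $\gamma([-R,R])$, $\gamma\in\mathcal G$. Countably many such sets $G$ cover $L(u)$, so it suffices to prove that $\Hs^{n-1}(G)=0$. The constants below depend only on $n,B,\ell,R$.

\smallskip
\noindent\textbf{Step 1}: for $\gamma,\tilde\gamma\in\mathcal G$ and $|t|\leq\ell$,
\begin{equation}\label{lip}
\sup_{|s|\leq R}d(\gamma(s),\tilde\gamma(s))\leq C\,d(\gamma(t),\tilde\gamma(t)).
\end{equation}
For $z\in B$ we have
\begin{equation}\label{sandwich}
c+2\ell-d(z,\gamma(2\ell))\leq u(z)\leq c-2\ell+d(z,\gamma(-2\ell)).
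\end{equation}
At $x=\gamma(t)$ both bounds have value $u(x)$ and gradient $\dot\gamma(t)$, and their Hessians are uniformly bounded in $B_{\ell/2}(x)$. So, in a fixed global chart of $M$,
\[
|u(z)-u(x)-p(z-x)|\leq C|z-x|^2,
\]
where $p$ is the covector dual to $\dot\gamma(t)$. The same holds at $\tilde x=\tilde\gamma(t)$ with a covector $\tilde p$. Let $r=|x-\tilde x|$ be small and let $e$ be a unit vector. Computing $u(\tilde x+re)-u(\tilde x)$ from the two expansions we get $|(p-\tilde p)(e)|\leq Cr$; if $r=0$, both covectors equal $du(x)$. Hence $|p-\tilde p|\leq C|x-\tilde x|$, which is trivial when $r$ is not small. Now \eqref{lip} follows from the smoothness of the geodesic flow.

\smallskip
\noindent\textbf{Step 2}: for $\gamma\in\mathcal G$ and small $r$, let $T_\gamma$ be the tube $\{|t|<\ell,\ |y|<r\}$ in Fermi coordinates $(t,y)$ along $\gamma$. Then
\begin{equation}\label{tube}
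\int_{T_\gamma}\nu\geq C^{-1}r^{n-2}.
\end{equation}
Indeed, \eqref{sandwich} gives $|u(t,y)-c-t|\leq Cr^2$ in the closed tube, and the curves $t\mapsto(t,y)$ have speed at most $\cosh r$. Hence $\int_{-\ell}^\ell(1-|\nabla u|)\,dt\leq Cr^2$ for a.e.\ $y$. The volume density does not depend on $t$, so the mean of $1-|\nabla u|$ on $T_\gamma$ is at most $Cr^2$. Since $\nu\geq(2(1-|\nabla u|))^{-1/2}$ and $|T_\gamma|$ is comparable to $r^{n-1}$, Jensen's inequality gives \eqref{tube}.

\smallskip
\noindent\textbf{Step 3}: conclusion. Let $T_{\gamma_1},\dots,T_{\gamma_N}$ be a maximal disjoint family of such tubes, and let $A_r$ be its union. By \eqref{tube},
\[
Nr^{n-2}\leq C\int_{A_r}\nu,\qquad |A_r|\leq CNr^{n-1}\leq Cr\int_B\nu.
\]
By the absolute continuity of the integral, $Nr^{n-2}\to0$ as $r\to0$. For any $\gamma\in\mathcal G$ the tube $T_\gamma$ meets some $T_{\gamma_i}$, so $d(\gamma(t),\gamma_i(t'))<2r$ for some $|t|,|t'|<\ell$. Then $|t-t'|=|u(\gamma(t))-u(\gamma_i(t'))|<2r$, and therefore $d(\gamma(t),\gamma_i(t))<4r$. By \eqref{lip}, $G$ lies within distance $Cr$ of $\bigcup_i\gamma_i([-R,R])$. So $G$ is covered by at most $CN/r$ balls of radius $Cr$, and $(N/r)r^{n-1}\to0$.
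\end{proof}

\section{Derivation of the Euler-Lagrange equation}

We begin with the key estimate.

\begin{lemma}\label{key}
Let $S\subset M$ be a bounded open set, let $h$ be ruled in $S$ and let $\e>0$. Let $w\in C(\overline S)$ be locally Lipschitz in $S$, with $|\nabla w|\leq1+\e$. Assume that $h<w$ in $S$ and $h=w$ on $\partial S$. Then
\[
\int_S(1-|\nabla w|)\leq(n-1)(2+\diam S)\,\e\,|S|.
\]
\end{lemma}

\begin{proof}
Set $g:=w-h$. Given $x\in S$, take $y$ as in \eqref{foot} and put $t:=d(x,y)$. Since $h(y)=w(y)$,
\begin{equation}\label{gap}
0<g(x)=w(x)-w(y)-t\leq\e t.
\end{equation}
Let $y'$ be the midpoint of $[y,x]$. For $z$ near $x$ the segment $[y',z]$ lies in $S$, so $h(z)\leq h(y')+d(y',z)$, with equality at $z=x$. At $x$, the Hessian of this smooth support function is bounded by $\coth(t/2)$. By \eqref{gap}, its Laplacian is at most
\[
(n-1)\coth(t/2)\leq(n-1)\Big(1+\frac2t\Big)\leq(n-1)\Big(1+\frac{2\e}{g(x)}\Big).
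\]
Since $t\geq\dist(x,\partial S)$, the bound on the Hessian is locally uniform, and so $h$ is locally semiconcave in $S$. Thus $\Delta h$ is a Radon measure with non-positive singular part. Its density is the Alexandrov Laplacian of $h$, which cannot exceed that of an upper support function. Hence
\[
\Delta h\leq(n-1)(1+2\e/g)\qquad\text{in the sense of distributions in $S$}.
\]
We test this inequality with $(g-\tau)_+\in\Lip_c(S)$ and let $\tau\to0^+$. Using \eqref{gap} again,
\[
-\int_S\nabla g\cdot\nabla h\leq(n-1)\int_S(g+2\e)\leq(n-1)(2+\diam S)\,\e\,|S|.
\]
Finally, $|\nabla h|=1$ a.e., so $-\nabla g\cdot\nabla h=1-\nabla w\cdot\nabla h\geq1-|\nabla w|$.
\end{proof}

Next we construct admissible variations in an arbitrary direction. Minimality plays no role here.

\begin{proposition}\label{variation}
Let $V$ be a bounded open set, let $u\in C(\overline V)$ be weakly spacelike with $\nu\in L^1(V)$, and let $\eta\in\Lip_c(V)$. There are functions $u_\e=u+\e\eta_\e\in X(V,u)$, $\e>0$, such that:
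\begin{itemize}
\item[i)] $\min_{\overline V}\eta\leq\eta_\e\leq\max_{\overline V}\eta$;
\item[ii)] $\eta_\e\to\eta$ at every point of $V\setminus L(u)$ as $\e\to0$;
\item[iii)] $\e^{-1}\big(\sqrt{1-|\nabla u_\e|^2}-\sqrt{1-|\nabla u|^2}\big)\to-\nu\nabla u\cdot\nabla\eta$ in $L^1(V)$ as $\e\to0$;
\item[iv)] if $u>\underline u_V$ on $\supp\eta$, then $\eta_\e\leq\eta$ for small $\e$.
\end{itemize}
\end{proposition}

\begin{proof}
By rescaling $\e$ we may assume $|\nabla\eta|\leq1$. Set
\[
v:=u+\e\eta,\qquad w:=\max\{v,\underline u_V\},
\]
and let $u_\e$ be the largest element of $X(V,u)$ which does not exceed $w$. All these functions agree with $u$ on $\partial V$. Consider the open subsets of $V$
\[
S_1:=\{v<\underline u_V\},\qquad S_2:=\{u_\e<w\},\qquad S:=S_1\cup S_2.
\]
By Lemma \ref{envelope}, the hypotheses of Lemma \ref{key} hold for the pair $(-\underline u_V,-v)$ on $S_1$ and for the pair $(u_\e,w)$ on $S_2$. Moreover $|\nabla u_\e|=1$ a.e.\ in $S$, and $u_\e=v$ outside $S$.

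\smallskip
\noindent\textbf{Step 1}: proof of i) and iv). Note that $\min\eta\leq0\leq\max\eta$. We have $w\leq u+\e\max\eta$, while $\max\{u+\e\min\eta,\underline u_V\}$ belongs to $X(V,u)$ and does not exceed $w$. This gives i). Under the assumption of iv) we have $w=v$ for small $\e$, so $u_\e\leq v$.

\smallskip
\noindent\textbf{Step 2}: proof of ii). Let $x\in V\setminus L(u)$ and $0<r<\dist(x,\partial V)$. Then
\begin{equation}\label{strict}
\max_{d(x,z)=r}|u(x)-u(z)|<r.
\end{equation}
We have $|\underline u_V-u|\leq\e\|\eta\|_\infty$ on $\overline{S_1}$, and $|u_\e-u|\leq\e\|\eta\|_\infty$ everywhere. Suppose that $x\in S_i$ and that the corresponding segment in \eqref{foot} has length at least $r$. Its point $z$ at distance $r$ from $x$ then satisfies $|u(x)-u(z)|\geq r-2\e\|\eta\|_\infty$, which contradicts \eqref{strict} for small $\e$. So for small $\e$ these segments are shorter than $r$, and \eqref{gap} gives $0\leq w-v\leq\e r$ and $0\leq w-u_\e\leq\e r$ at $x$. Thus $|\eta_\e(x)-\eta(x)|\leq r$, and $r$ is arbitrarily small.

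\smallskip
\noindent\textbf{Step 3}: the area lost over $S$. We have $|\nabla w|=1$ a.e.\ in $S_1$ and $\nabla w=\nabla v$ a.e.\ outside $S_1$. So the two applications of Lemma \ref{key} give
\[
\int_{S_1}(1-|\nabla v|)\leq C\e|S_1|,\qquad\int_{S_2\setminus S_1}(1-|\nabla v|)\leq C\e|S_2|,
\]
with $C=C(n,\diam V)$. Since $|\nabla v-\nabla u|\leq\e$, it follows that $\int_S\nu^{-2}\leq2\int_S(1-|\nabla u|)\leq C\e|S|$. By the Cauchy-Schwarz inequality,
\[
\int_S\nu^{-1}\leq C\sqrt\e\,|S|,\qquad |S|^2\leq\int_S\nu\int_S\nu^{-1}.
\]
Combining the two inequalities we obtain
\begin{equation}\label{loss}
|S|\leq C\sqrt\e\int_S\nu,\qquad\int_S\nu^{-1}\leq C\e\int_S\nu.
\end{equation}
As $\nu\in L^1(V)$, the first one shows that $|S|\to0$, and hence that $\int_S\nu\to0$.

\smallskip
\noindent\textbf{Step 4}: proof of iii). Let $D_\e$ be the difference quotient in iii). In $S$ we have $D_\e=-(\e\nu)^{-1}$, so by \eqref{loss}
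\[
\int_S|D_\e+\nu\nabla u\cdot\nabla\eta|\leq C\int_S\nu\to0.
\]
Almost everywhere in $V\setminus S$ we have $|\nabla v|=|\nabla u_\e|\leq1$ and
\[
D_\e=-\frac{2\nabla u\cdot\nabla\eta+\e|\nabla\eta|^2}{\sqrt{1-|\nabla v|^2}+\sqrt{1-|\nabla u|^2}}.
\]
Hence, for $\e\leq 1$, the function $\mathbf 1_{V\setminus S}\,|D_\e+\nu\nabla u\cdot\nabla\eta|$ is bounded by $4\nu$, and it tends to zero a.e. We conclude by dominated convergence.
\end{proof}

\begin{theorem}\label{EL}
Let $u$ be a local minimizer in $\Omega$ with $\nu\in L^1_\loc(\Omega)$. Then $\Q(u)=m\,f(q,u)\,\mu$ for a Borel function $m:\Omega\to[0,1]$ which equals $1$ outside $L(u)$.
\end{theorem}

\begin{proof}
Write $L=L(u)$ and $\sigma:=e^{-\kappa u}f(q,u)\,\mu$. For $\eta\in\Lip_c(\Omega)$ set
\[
\mathcal T(\eta):=\int_\Omega e^{-\kappa u}\big(\nu\nabla u\cdot\nabla\eta+\kappa\nu^{-1}\eta\big),\qquad\mathcal R(\eta):=\mathcal T(\eta)-\int_{\Omega\setminus L}\eta\,d\sigma.
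\]
Let $V\Subset\Omega$ be open, let $\eta\in\Lip_c(V)$, and let $u_\e$ be given by Proposition \ref{variation}. We know from Proposition \ref{small} that $|L|=0$. Hence i)--iii) and dominated convergence give
\[
0\leq\frac{I(u_\e;V)-I(u;V)}{\e}=\mathcal T(\eta)-\int_V\eta_\e\,d\sigma+o(1).
\]
Using i) and ii) once more,
\begin{equation}\label{defect}
\mathcal R(\eta)\geq\limsup_{\e\to0}\int_{V\cap L}\eta_\e\,d\sigma.
\end{equation}
If $0\leq\eta\leq1$, we apply \eqref{defect} and i) to $\eta$ and to $-\eta$, and we find
\[
-\sigma^-(V\cap L)\leq\mathcal R(\eta)\leq\sigma^+(V\cap L).
\]
So $\mathcal R$ is a signed Radon measure, and $-\sigma^-(E\cap L)\leq\mathcal R(E)\leq\sigma^+(E\cap L)$ for all open $E\Subset\Omega$. By outer regularity this holds for all Borel $E\Subset\Omega$. By the Radon-Nikodym theorem, $\mathcal T(\eta)=\int\eta\,m\,d\sigma$ with $m$ as in the statement. It remains to choose $\eta=e^{\kappa u}\zeta$, with $\zeta\in\Lip_c(\Omega)$, and to use $\nu|\nabla u|^2+\nu^{-1}=\nu$.
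\end{proof}

\section{Two comparison lemmas}

In this section $u_1,u_2$ are weakly spacelike in $\Omega$, with $\nu_i:=\nu(u_i)\in L^1_\loc(\Omega)$, and $\Q(u_i)=\rho_i$ are signed Radon measures. We assume that $\{|u_1-u_2|\geq\tau\}$ is a compact subset of $\Omega$ for every $\tau>0$. We set
\[
\xi:=\nu_1\nabla u_1-\nu_2\nabla u_2,\qquad\Theta:=\nu_1\nu_2(1-\nabla u_1\cdot\nabla u_2)-1,\qquad\mathcal B[\zeta]:=\xi\cdot\nabla\zeta+\kappa(\nu_1-\nu_2)\zeta,
\]
so that $\int\mathcal B[\zeta]=\int\zeta\,d(\rho_1-\rho_2)$ for $\zeta\in\Lip_c(\Omega)$. By the reversed Cauchy-Schwarz inequality for the unit timelike vectors $\nu_i(\nabla u_i,1)$, we have $\Theta\geq0$, with equality only where $\nabla u_1=\nabla u_2$. A direct computation gives
\begin{equation}\label{ident}
\xi\cdot\nabla u_1-(\nu_1-\nu_2)=\Theta/\nu_1,\qquad\xi\cdot\nabla u_2-(\nu_1-\nu_2)=-\Theta/\nu_2.
\end{equation}

\begin{lemma}\label{comparison}
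Let $\zeta_\tau:=\big(\int_{u_2+\tau}^{u_1}e^{-\kappa s}ds\big)_+$. If $\int\zeta_\tau\,d(\rho_1-\rho_2)\leq0$ for every $\tau>0$, then $u_1\leq u_2$.
\end{lemma}

\begin{proof}
We have $\zeta_\tau\in\Lip_c(\Omega)$. Put $z_1:=e^{-\kappa u_1}$ and $z_2:=e^{-\kappa(u_2+\tau)}$. On $\{u_1>u_2+\tau\}$ we have $\nabla\zeta_\tau=z_1\nabla u_1-z_2\nabla u_2$ and $\kappa\zeta_\tau=z_2-z_1$, so \eqref{ident} yields $\mathcal B[\zeta_\tau]=(z_1/\nu_1+z_2/\nu_2)\Theta$. By assumption, $\Theta=0$ a.e.\ on this set. Thus $(u_1-u_2-\tau)_+$ has zero gradient and compact support, so it vanishes.
\end{proof}

\begin{lemma}\label{atom}
Let $|u_1|,|u_2|\leq T$ and $s:=u_1-u_2$. Let $x\neq y$ be points of $\Omega$ with $s(x)\geq\max\{0,s(y)\}$. Assume that $\rho_2-\rho_1=a\delta_x-b\delta_y+\theta$, where $a,b>0$ and $\theta$ is a finite signed measure. Then $a\leq e^{2|\kappa|T}|\theta|(\Omega)$.
\end{lemma}

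\begin{proof}
Let $z:=e^{-\kappa u_2}$ if $\kappa\geq0$, and $z:=e^{-\kappa u_1}$ if $\kappa<0$. By \eqref{ident}, $\mathcal B[z]\geq0$ and $\xi\cdot\nabla s\geq0$. Fix $\chi\in\Lip_c(\Omega)$ with $0\leq\chi\leq1$, $\chi(x)=1$, $\chi(y)=0$, and for $\tau>0$ set
\[
G:=\min\Big\{1,\Big(\frac{s-s(x)}\tau+2\chi-1\Big)_+\Big\}.
\]
Then $G(x)=1$, $G(y)=0$, and $G$ vanishes outside the compact set $\supp\chi\cup\{s\geq\tau\}$. Where $0<G<1$ we have $|s-s(x)|<2\tau$. Therefore
\[
\mathcal B[zG]=G\,\mathcal B[z]+z\,\xi\cdot\nabla G\geq-2z|\xi||\nabla\chi|\,\mathbf 1_{\{|s-s(x)|<2\tau\}}.
\]
Since $\xi\in L^1_\loc$ and $\xi=0$ a.e.\ on $\{s=s(x)\}$, the integral of the right-hand side tends to zero with $\tau$. On the other hand,
\[
\int\mathcal B[zG]=\int zG\,d(\rho_1-\rho_2)\leq-ae^{-|\kappa|T}+e^{|\kappa|T}|\theta|(\Omega),
\]
and the conclusion follows.
\end{proof}

\section{Proofs of Theorem \ref{main} and Theorem \ref{meas}}

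\begin{proof}[Proof of Theorem \ref{meas}]
Let $u\in X(\Omega,\varphi)$ be a local minimizer, which exists by Proposition \ref{exist}. By \eqref{noline} and Proposition \ref{integrable}, $\nu\in L^1_\loc(\Omega)$. Proposition \ref{small} and Theorem \ref{EL} now give the first assertion. If $n=2$, or if $\mu$ vanishes on $\Hs^{n-1}$-null sets, then $\mu(L(u))=0$ and $u$ solves \eqref{E}. Uniqueness follows from Lemma \ref{comparison}, because for two solutions we have $f(q,u_1)\leq f(q,u_2)$ wherever $\zeta_\tau>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We take $\kappa=\mp n$ and $f(q,t)=\mp ne^tH(e^tq)$. Existence and a) follow from the previous proof. For b), put $t_i=\log r_i$, and redefine $f(q,t)$ as $f(q,t_1)$ for $t<t_1$ and as $f(q,t_2)$ for $t>t_2$. Proposition \ref{exist} ii) gives a local minimizer with values in $[t_1,t_2]$. It is bounded, so \eqref{noline} applies and we conclude as before.

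It remains to prove c) for these local minimizers. The idea is to write $\Sigma(u)$ locally as a cartesian graph. In Steps 1--3 we use only that $u$ is a local minimizer without light lines and that $f$ is locally bounded. Replacing $u$ by $-u$, and $f(q,t)$ by $-f(q,-t)$, we may therefore assume there that $\kappa=-n$.

\smallskip
\noindent\textbf{Step 1}: cartesian competitors. In the coordinates $(t,q)\mapsto e^tq$ the Minkowski metric is $e^{2t}(-dt^2+g_{\HH^n})$. So $\int e^{nu}\sqrt{1-|\nabla u|^2}$ is the area of $\Sigma(u)$, and the volume element is $e^{(n+1)t}dt\,dq$. Moreover
\begin{equation}\label{causal}
\langle e^tq-e^{t'}q',e^tq-e^{t'}q'\rangle=2e^{t+t'}\big(\cosh d(q,q')-\cosh(t-t')\big).
\end{equation}
Fix $q_0\in\Omega$ and a ball $V\Subset\Omega$ centered at $q_0$. Let $\Sigma$ be the part of $\Sigma(u)$ over $V$. By \eqref{causal} no two points of $\Sigma$ are timelike separated. Hence $\Sigma$ is the cartesian graph of a $1$-Lipschitz function $v$ on a set $W\subset\R^n$, which is open by invariance of domain. The correspondence between $V$ and $W$ is locally bi-Lipschitz, and by \eqref{causal} it matches the light segments of $u$ with those of $v$. We extend $v$ to a $1$-Lipschitz function on $\R^n$.

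Let $B\Subset W$ be a ball centered at the point corresponding to $q_0$. We take it so small that the graphs of all $v'\in X(B,v)$ lie in a fixed compact convex subset of $\mathcal C_V$. Extend such a $v'$ by $v$. Every timelike line meets each of the two entire graphs exactly once, and the graphs coincide outside $B\times\R$. So the graph of $v'$ over $W$ is the radial graph of a function $\psi$ on $V$, which equals $u$ near $\partial V$. By \eqref{causal}, $\psi\in X(V,u)$.

\smallskip
\noindent\textbf{Step 2}: $v$ is a maximizer for a bounded datum. Write $A(v'):=\int_B\sqrt{1-|\nabla v'|^2}$. Areas do not depend on the parametrization. The volume between the two graphs is
\[
\int_B|v'-v|=\frac1{n+1}\int_V|e^{(n+1)\psi}-e^{(n+1)u}|.
\]
Since $f$ is locally bounded, $I(u;V)\leq I(\psi;V)$ gives a constant $\Lambda$ such that
\[
A(v')-A(v)\leq\Lambda\|v'-v\|_{L^1(B)}\qquad\text{for all }v'\in X(B,v).
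\]
As a function of $v'-v\in L^1(B)$, the left-hand side is concave on a convex set, the right-hand side is convex and continuous, and both vanish at zero. By the Hahn-Banach theorem there is $\rho\in L^\infty(B)$ such that $A(v')-A(v)\leq-\int_B\rho(v'-v)$ for all $v'\in X(B,v)$. So Theorem \ref{BS} applies to $v$.

\smallskip
\noindent\textbf{Step 3}: $W^{2,p}$ regularity. By Theorem \ref{BS}, a light segment of $u$ ending at $q_0$ can be prolonged beyond $q_0$. As $q_0$ is arbitrary and $u$ has no light lines, $L(u)=\emptyset$. Therefore the second part of Theorem \ref{BS} applies too. Thus $v\in C^1\cap W^{2,2}_\loc$ solves a linear elliptic equation in non-divergence form, with continuous coefficients and bounded right-hand side. Hence $v\in W^{2,p}_\loc(B)$ for all $p<\infty$, see \cite[Chapter 9]{GT}. Its graph is spacelike, and so it is transversal to the rays. It follows that $u\in W^{2,p}$ and $|\nabla u|<1$ near $q_0$.

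\smallskip
\noindent\textbf{Step 4}: higher regularity. We now know that $u\in C^{1,\beta}_\loc(\Omega)$ for all $\beta<1$, and that the equation in \eqref{P} is locally uniformly elliptic at $u$. If $H\in C^{k,\alpha}_\loc$, Schauder theory \cite[Theorem 9.19]{GT} and induction give $u\in C^{k+2,\alpha}_\loc(\Omega)$.
\end{proof}

\section{Proofs of Theorem \ref{sharp} and Theorem \ref{entire}}

In this section $n\geq3$. We use global coordinates $(t,y)\in\R\times\R^{n-1}$ on $M$, with origin in $\Omega$, in which the metric is $dt^2+\omega(t)^2|dy|^2$. Here $\omega(t)=e^t$ for $\HH^n$, and $\omega=1$ for $\R^n$. The lines $y=\mathrm{const}$ are unit speed geodesics. Fix $r\in(0,1]$ with $[-r,r]\times\{|y|\leq2r\}\subset\Omega$.

Let $Z_0\subset[0,1]$ be the symmetric Cantor set whose $k$-th generation consists of $2^k$ intervals of length $l_k=2^{-k}(k+1)^{-2}$. Set $Z:=Z_0\times[0,1]^{n-3}\times\{0\}\subset\R^{n-1}$. The $l_k$-neighbourhood of $Z$ has measure at most $Cl_k(k+1)^{-2}$, and $l_k\leq8l_{k+1}$. Summing over $k$ we get
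\begin{equation}\label{Z}
\dist(\cdot,Z)^{-1}\in L^1_\loc(\R^{n-1}).
\end{equation}
For every $s<1$, the natural probability measure on $Z_0$ gives mass at most $C_sl^s$ to intervals of length $l$. Let $\vartheta$ be its product with the Lebesgue measure of $[0,1]^{n-3}$, seen as a measure on $Z$. Then $dt\otimes\vartheta$ vanishes on all sets of Hausdorff dimension less than $n-1$. After a dilation we may assume that $0\in Z\subset\{|y|<r\}$. For the results on point charges one may simply take $Z=\{0\}$, which satisfies \eqref{Z} because $n\geq3$.

\begin{lemma}\label{model}
Let $\Omega$ be bounded, or let $\Omega=\R^n$ and $\kappa=0$. There are $\ell>0$ and a weakly spacelike $U\in\Lip_c(\Omega)$ such that $U(t,y)=t$ on $[-\ell,\ell]\times Z$, $\nu(U)\in L^1_\loc(\Omega)$, and $\rho_U:=\Q(U)$ is a finite signed measure which vanishes on $\Hs^{n-1}$-null sets.
\end{lemma}

\begin{proof}
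Let $D$ be a regularized distance from $Z$ \cite[Chapter VI, Theorem 2]{Stein}: it is comparable to $\dist(\cdot,Z)$, and off $Z$ it is smooth, with $|\partial D|\leq C$ and $|\partial^2D|\leq C/D$. Let $\chi\in C^\infty_c(\{|y|<2r\})$, with $0\leq\chi\leq1$ and $\chi=1$ for $|y|\leq r$. Set $\beta:=1-\chi e^{-D^2}$. Near $Z$ this function is comparable to $\dist(\cdot,Z)^2$, and there is $A>0$ such that, off $Z$,
\[
0<\beta\leq1,\qquad|\partial\beta|^2\leq A\beta,\qquad|\partial^2\beta|\leq A.
\]
Choose $\ell>0$ with $3\ell\leq r$ and $e^2\ell^2A\leq1/2$. Let $h$ be the odd function which equals $t$ on $[0,\ell]$, $(3\ell-t)/2$ on $[\ell,3\ell]$, and $0$ on $[3\ell,\infty)$. We define
\[
U(t,y):=h(t)(1-\beta(y)).
\]
Then
\[
P:=1-|\nabla U|^2=1-(h')^2(1-\beta)^2-h^2\omega^{-2}|\partial\beta|^2\geq\beta/2,
\]
so $\nu(U)\leq\sqrt2\,\beta^{-1/2}$, which is locally integrable by \eqref{Z}.

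Off $\R\times Z$ and the four hypersurfaces $t=\pm\ell,\pm3\ell$, we have $h''=0$, and therefore
\[
|\partial_tP|\leq C\beta,\qquad|\partial_yP|+|\partial_yU|\leq C\beta^{1/2},\qquad|\Delta U|\leq C.
\]
Hence on this open set
\[
|\dv(\nu\nabla U)|=\big|P^{-1/2}\Delta U-\tfrac12P^{-3/2}\nabla P\cdot\nabla U\big|\leq C\beta^{-1/2}.
\]
The jumps of the normal component of $\nu\nabla U$ across the four hypersurfaces are also bounded by $C\beta^{-1/2}$. All these terms have compact support and are integrable by \eqref{Z}.

Finally, $\R\times Z$ does not contribute to the distributional divergence. To see this, multiply a test function by $\min\{1,(\tau^{-1}\dist(y,Z)-1)_+\}$ and integrate by parts. Since $\nu\,\partial_yU$ is bounded, the term containing the gradient of the cut-off is at most $C\tau^{-1}|\{y;\ \dist(y,Z)<2\tau\}|$. By \eqref{Z}, this tends to zero with $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
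a) Let
\[
\rho:=\rho_U+e^{\kappa U}\sgn(t)\,\mathbf 1_{\{|t|<\ell\}}\,dt\otimes\vartheta.
\]
This finite measure vanishes on all sets of dimension less than $n-1$. Suppose that $u$ is a weak solution. For $y\in Z$, the function $u-U$ is non-increasing in $t\in[-\ell,\ell]$.

We apply Lemma \ref{comparison} with $(u_1,u_2)=(u,U)$. The function $e^{\kappa U}\zeta_\tau=\big(\int_\tau^{u-U}e^{-\kappa s}ds\big)_+$ is non-increasing on each of these segments, so its integral against $\sgn(t)\,dt$ is non-positive. Hence $u\leq U$. Next we take $(u_1,u_2)=(U,u)$. Now $e^{\kappa U}\zeta_\tau=\big(\int_{u-U+\tau}^0e^{-\kappa s}ds\big)_+$ is non-decreasing and $\rho_1-\rho_2$ has the opposite sign, so $U\leq u$. Thus $u=U$, which is impossible because $\rho\neq\rho_U$.

b) Let $q_\pm:=(\pm\ell,0)$, and suppose that $u$ is a weak solution. We have $|u|,|U|\leq T:=\diam\Omega$ and
\[
(U-u)(q_+)\geq(U-u)(q_-).
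\]
If $(U-u)(q_+)\geq0$, we apply Lemma \ref{atom} with $(u_1,u_2)=(U,u)$, $x=q_+$, $y=q_-$ and $\theta=-\rho_U$. Otherwise we apply it with $(u_1,u_2)=(u,U)$, $x=q_-$, $y=q_+$ and $\theta=\rho_U$, exchanging $a$ and $b$. In either case
\begin{equation}\label{bound}
\min\{a,b\}\leq e^{2|\kappa|T}|\rho_U|(\Omega),
\end{equation}
and the right-hand side does not depend on $a,b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
a) The function $u=u_\rho$ is a bounded local minimizer in $\R^n$, with $\kappa=0$, $\mu=|\rho|$ and $f=d\rho/d|\rho|$. So it has no light lines, and Propositions \ref{integrable} and \ref{small} apply. Changing the signs of $u$ and $\rho$ if necessary, we may assume that $\rho^+(L)=0$, where $L=L(u)$.

Let $\eta\in\Lip_c(\R^n)$ and $V=B_R(0)$. By Lemma \ref{envelope} and \eqref{foot}, $\underline u_V\leq\|u\|_\infty-\dist(\cdot,\partial V)$. So $u>\underline u_V$ on $\supp\eta$ for large $R$, and Proposition \ref{variation} iv) gives $\eta_\e\leq\eta$ for small $\e$. As $\rho\leq0$ on $L$, \eqref{defect} yields $\mathcal R(\eta)\geq\int_L\eta\,d\rho$, that is,
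\[
\int_{\R^n}\nu\nabla u\cdot\nabla\eta\geq\int_{\R^n}\eta\,d\rho.
\]
Replacing $\eta$ by $-\eta$ we get equality.

b) The proof of \eqref{bound} applies to $\Omega=\R^n$, $\kappa=0$ and a solution vanishing at infinity. It shows that $\min\{a,b\}\leq|\rho_U|(\R^n)$ when the charges are placed at $q_\pm$, whose distance is $2\ell$. The general case follows by a rigid motion and the rescaling $u\mapsto\lambda^{-1}u(\lambda\,\cdot)$, which divides distances by $\lambda$ and charges by $\lambda^{n-1}$. We can thus take $c_n=(2\ell)^{1-n}|\rho_U|(\R^n)$.
\end{proof}

\end{document}
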